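\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[colorlinks=true, citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}

\title{On Vizing's edge colouring question for multigraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Vizing asked in 1965 whether every proper edge colouring of a multigraph can be turned into an optimal one by Kempe changes. The answer is known to be positive for simple graphs. We prove that it is positive for every multigraph, except possibly when the chromatic index $\chi'$ equals the maximum degree $\Delta$ and exactly $\Delta+1$ colours are available. We also prove that all $k$-edge-colourings of a multigraph are Kempe-equivalent as soon as $k\geq\chi'+2$. The argument is self-contained and includes a short proof of the Goldberg--Seymour theorem.
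\end{abstract}

\section{Introduction}\label{sec:intro}

Multigraphs are finite and loopless, and colourings are proper edge colourings. A \emph{$k$-colouring} takes its colours in $\{1,\ldots,k\}$. We write $\Delta(G)$ for the maximum degree of $G$ and $\chi'(G)$ for its chromatic index. A \emph{Kempe change} exchanges two colours on one component of the subgraph formed by the edges with these colours. Two $k$-colourings are \emph{Kempe-equivalent} if they are linked by Kempe changes that only involve colours in $\{1,\ldots,k\}$.

Vizing~\cite{vizing64} used Kempe changes to bring any colouring of a simple graph down to $\Delta(G)+1$ colours. When he extended his work to multigraphs, he asked whether the same operation always leads to an optimal colouring.

\begin{question}[\cite{vizing65}]\label{qu:vizing}
Let $G$ be a multigraph and $k>\chi'(G)$. Is every $k$-colouring of $G$ Kempe-equivalent to a $\chi'(G)$-colouring?
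\end{question}

For simple graphs the question is settled. Mohar~\cite{mohar} proved that all $k$-colourings are Kempe-equivalent when $k\geq\chi'(G)+2$. The case $k=\chi'(G)+1$ was solved for small maximum degree~\cite{mms,ac}, then for triangle-free graphs by Bonamy, Defrain, Klimo\v{s}ov\'a, Lagoutte and Narboni~\cite{bdkln}, and finally in general.

\begin{theorem}[Narboni~\cite{narboni}]\label{th:narboni}
All $(\chi'(G)+1)$-colourings of a simple graph $G$ are Kempe-equivalent.
\end{theorem}

These proofs rely on fans, which lose their power in the presence of parallel edges, and the multigraph case is posed as a challenge in~\cite{bdkln}. McDonald, Mohar and Scheide~\cite{mms} showed that all $(\Delta+1)$-colourings of a multigraph are Kempe-equivalent when $\Delta\leq3$, and that all $6$-colourings are when $\Delta=4$. We obtain a bound that holds for all multigraphs and does not depend on the multiplicity.

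\begin{theorem}\label{th:main}
For every multigraph $G$ and every $k\geq\chi'(G)+2$, all $k$-colourings of $G$ are Kempe-equivalent.
\end{theorem}

The bound is within one of the best possible, since the $\chi'$-colourings of $K_5$ are not all Kempe-equivalent~\cite{mms}. We derive Theorem~\ref{th:main} from a statement about removing one colour. Let $\Gamma(G)$ be the maximum of $\lceil 2|E(G[S])|/(|S|-1)\rceil$ over the vertex sets $S$ of odd size at least $3$, or $0$ if there is no such set. Colour classes are matchings, so $\chi'(G)\geq\Gamma(G)$.

\begin{theorem}\label{th:reduce}
For every multigraph $G$ and every $k>\max\{\Delta(G)+1,\Gamma(G)\}$, each $k$-colouring of $G$ is Kempe-equivalent to a $(k-1)$-colouring.
\end{theorem}

\begin{corollary}\label{cor:main}
Question~\ref{qu:vizing} has a positive answer whenever $k\geq\Delta(G)+2$. In particular, it has a positive answer for every multigraph with $\chi'(G)>\Delta(G)$.
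\end{corollary}

This falls short of a complete answer in exactly one case: $\chi'(G)=\Delta(G)$ and $k=\Delta(G)+1$, where $G$ has parallel edges. We do not settle that case.

\subsection*{Relation to the Goldberg--Seymour theorem}

Theorem~\ref{th:reduce} implies that $\chi'(G)\leq\max\{\Delta(G)+1,\Gamma(G)\}$. This was conjectured by Goldberg~\cite{goldberg} and Seymour~\cite{seymour} and proved, in 91 pages, by Chen, Jing and Zang~\cite{cjz}. Algorithmic proofs were later given in preprints by Jing~\cite{jing} and by Chen, Hao, Yu and Zang~\cite{chyz}. These two are the closest earlier works. Both recolour by Kempe changes, and the extension procedure of~\cite{chyz} is explicitly designed to stay within a Kempe class, which would give Theorem~\ref{th:reduce}. However, Jing reports an unresolved case in~\cite{chyz}, and his own structural results are stated for critical edges. We therefore prove Theorem~\ref{th:reduce} from scratch. As far as we know, Theorem~\ref{th:main} and Corollary~\ref{cor:main} have not appeared before.

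Many of the ingredients are borrowed.
\begin{itemize}
\item The induction on colour classes that gives Theorem~\ref{th:main} is Mohar's~\cite{mohar}.
\item The proof of Lemma~\ref{lem:trees} adapts the arguments of Kierstead~\cite{kierstead} and Tashkinov~\cite{tashkinov}.
\item Stable colourings, reserved pairs of colours, the shortening of tails in Lemma~\ref{lem:tails}, and the case distinction on the last edge of a repeated boundary colour are found in~\cite{cjz}.
\item Extension along ears comes from Asplund and McDonald~\cite{am} and from~\cite{jing,chyz}. The proof of Lemma~\ref{lem:ears} adapts an iteration from~\cite[Section~3]{chyz}.
\end{itemize}
Our proof is short for two reasons. First, the reserved colours are chosen afresh at every extension, which removes the need for hierarchies of trees. Second, ears are used only when the last boundary edge is known to lead out of the structure, and they are then added all at once.

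\subsection*{General setting of the proof}

A vertex \emph{misses} a colour if no edge incident with it has that colour. Everything follows from the next statement.

\begin{theorem}\label{th:dense}
Let $H$ be a multigraph with $\Delta(H)\leq q-1$, and let $x,y$ be distinct vertices of degree at most $q-2$. Let $\CC$ be a Kempe-equivalence class of $q$-colourings of $H$. If $x$ and $y$ miss no common colour under any colouring of $\CC$, then there is a set $S$ of odd size, containing $x$ and $y$, with $|E(H[S])|=q(|S|-1)/2$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:reduce}]
Let $q=k-1$. In a given Kempe class of $k$-colourings, take a colouring with the fewest edges coloured $k$, and suppose that some edge $e$, with ends $x$ and $y$, has colour $k$. Let $H$ be obtained by deleting the edges coloured $k$. Kempe changes of $H$ within $\{1,\ldots,q\}$ are Kempe changes of $G$. If they could make $x$ and $y$ miss a common colour, one more change would give that colour to $e$, contrary to minimality. As $\Delta(G)\leq q-1$, Theorem~\ref{th:dense} applies. The resulting set $S$ also spans $e$, so $\Gamma(G)>q$, a contradiction.
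\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We use induction on $p=\chi'(G)$, the case $p=0$ being trivial. Fix a $p$-colouring $\psi$, and let $M$ be its class of colour $p$. Start from any $k$-colouring. Since $k>p+1\geq\max\{\Delta(G)+1,\Gamma(G)\}$, Theorem~\ref{th:reduce} lets us empty the colour $k$. Give this colour to the edges of $M$ one at a time, then exchange $k$ and $p$ everywhere. All this is done by Kempe changes, and $M$ is now exactly the class of colour $p$. The other $k-1$ colours form a colouring of $G-M$, and $\chi'(G-M)\leq p-1$. By induction we reach $\psi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $\chi'(G)>\Delta(G)$, apply Theorem~\ref{th:reduce} until $\chi'(G)$ colours remain. Otherwise $k\geq\chi'(G)+2$ and Theorem~\ref{th:main} applies.
\end{proof}

From now on, $H$, $q$, $x$, $y$ and $\CC$ satisfy the hypotheses of Theorem~\ref{th:dense}. Note that every vertex misses at least one colour.

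For a vertex set $S$, let $m_\varphi(S)$ be the set of colours missed by some vertex of $S$ under $\varphi$. We write $m_\varphi(v)$ for $m_\varphi(\{v\})$, and omit $\varphi$ when it is clear. The set $S$ is \emph{elementary} if no colour is missed by two of its vertices. In that case $|m(S)|$ equals
\[
h(S)=\sum_{v\in S}\bigl(q-\deg(v)\bigr).
\]
An edge \emph{leaves} $S$ if it has exactly one end in $S$. A colour is \emph{closed for $S$} if no edge leaving $S$ has this colour, and $S$ is \emph{closed} if every colour of $m(S)$ is closed for $S$.

For distinct colours $a,b$, an \emph{$(a,b)$-chain} is a component of the spanning subgraph formed by the edges coloured $a$ or $b$. It is an even cycle or a path, possibly a single vertex. The term \emph{$(a,b)$-path} always refers to a whole chain. A vertex $v$ missing $a$ or $b$ is an end of such a path, which we call the $(a,b)$-path \emph{at} $v$. To \emph{swap} a chain is to perform the Kempe change on it. If $a$ and $b$ are closed for $S$, we can \emph{exchange them outside $S$} by swapping all the $(a,b)$-chains disjoint from $S$.

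It is sometimes convenient to place the missing colours of each vertex on \emph{half-edges} attached to it. Swapping a path then also recolours the half-edges that end it. Let $\partial S$ consist of the edges leaving $S$ and the half-edges at vertices of $S$. The number of times a colour appears in $\partial S$ has the parity of $|S|$. If $S$ is non-empty, elementary and closed, then each colour of $m(S)$ appears exactly once in $\partial S$, so $|S|$ is odd.

\section{Tree-like tools}\label{sec:tools}

Let $a\in m(S)$ be closed for $S$, and consider an edge of colour $b$ leaving $S$. Follow its $(a,b)$-chain away from $S$. There are two possible outcomes.
\begin{enumerate}
\item We come back to $S$, necessarily through another edge of colour $b$. The path traversed is an \emph{$(a,b)$-ear} of $S$.
\item We reach an end of the chain without coming back. The path traversed is an \emph{$(a,b)$-tail} of $S$, and its vertex in $S$ is its \emph{foot}.
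\end{enumerate}
Distinct $(a,b)$-tails are vertex-disjoint.

Let $P$ be an $(a,b)$-tail with foot $u$, and let $c\in m(u)$ be closed for $S$. Exchange $a$ and $c$ outside $S$, unless $a=c$. This turns $P$ into a whole $(c,b)$-path, which we then swap. We call this operation \emph{pulling $P$ in with $c$}. Afterwards $u$ misses $b$ instead of $c$, and the first edge of $P$ has colour $c$. No other edge incident with $S$ is recoloured, and the other vertices of $S$ keep their missing colours.

Our plan is to grow a set with the following property.

\begin{definition}
Let $R$ be elementary and let $a\in m(R)$. An $(a,b)$-path is \emph{loose} (for $R$) if it does not contain the vertex of $R$ that misses $a$. The set $R$ is \emph{rigid} if it is elementary and no loose $(a,b)$-path meets $R$, for any $a\in m(R)$ and any $b\neq a$.
\end{definition}

If $R$ is rigid and $a,b\in m(R)$, then the only $(a,b)$-path meeting $R$ has its ends in $R$. This gives the following.

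\begin{observation}\label{obs:rigid}
Let $R$ be rigid, let $a,b\in m(R)$ be distinct, and let $v\notin R$ miss $a$ or $b$. Then the $(a,b)$-path at $v$ is loose and avoids $R$. In particular, if an edge with a colour in $m(R)$ joins $R$ to a vertex outside $R$, then that vertex misses no colour of $m(R)$.
\end{observation}

Let $\varphi\in\CC$, let $R$ be a vertex set and let $D$ be a set of colours. We denote by $[\varphi]_{R,D}$ the set of colourings $\psi\in\CC$ such that
\begin{itemize}
\item each vertex of $R$ misses the same colours under $\psi$ as under $\varphi$, and
\item each colour of $m_\varphi(R)\cup D$ is carried by the same edges incident with $R$ under $\psi$ as under $\varphi$.
\end{itemize}

\begin{definition}\label{def:step}
Let $R$ and $X$ be disjoint non-empty vertex sets, $D$ a set of colours, $\varphi\in\CC$ and $A=m_\varphi(R)$. Let $F$ be a set of edges of $H[R\cup X]$ whose colours under $\varphi$ lie in $A\cup D$. Let $\FF$ be the set of colourings in $[\varphi]_{R,D}$ that coincide with $\varphi$ on $F$. We call $(R,X,D,F,\varphi)$ a \emph{step}, with \emph{family} $\FF$, if under every colouring of $\FF$
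\begin{enumerate}[(S1)]
\item $R$ is rigid, and
\item no vertex of $X$ misses a colour of $A$.
\end{enumerate}
A colour $s\in A$ is \emph{safe} if, under every colouring of $\FF$ and for every $b$, no $(s,b)$-path that is loose for $R$ contains an edge of $F$.
\end{definition}

The family of a step is preserved by two kinds of Kempe changes:
\begin{enumerate}[(K1)]
\item swapping a chain that avoids $R$ and contains no edge of $F$, for instance a loose $(s,b)$-path with $s$ safe;
\item swapping an $(a,b)$-chain with $a,b\notin A\cup D$.
\end{enumerate}

We now state the lemmas, and prove them in the subsections below. For the first two, fix a step and a set $\Sigma$ of $2|D|+2$ safe colours. Split $\Sigma$ into disjoint pairs, called $\Sigma_0$ and $\Sigma_\delta$ for $\delta\in D$. Write $X=\{v_1,\ldots,v_r\}$. Given a colouring of $\FF$ and a sequence $v_1,\ldots,v_p$ of distinct vertices outside $R$, with $p\geq r$, set
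\[
T_i=R\cup\{v_1,\ldots,v_i\},\qquad
C_i=\bigl(m(T_i)\setminus\Sigma\bigr)\cup\bigcup_{\delta\in D\cap m(T_i)}\Sigma_\delta .
\]
The sequence is a \emph{tree} if, for $r<i\leq p$, the vertex $v_i$ is joined to $T_{i-1}$ by an edge $e_i$ with a colour in $C_{i-1}$. Thus a tree never uses the pair $\Sigma_0$, and it uses the pair $\Sigma_\delta$ only after reaching a vertex that misses $\delta$.

\begin{lemma}\label{lem:trees}
For every colouring of $\FF$ and every tree $v_1,\ldots,v_p$, the set $T_p$ is elementary.
\end{lemma}

\begin{lemma}\label{lem:tails}
Suppose that $\Sigma\neq A$ or $|R|=1$. Under every colouring of $\FF$, for all $a\in m(R\cup X)\setminus\Sigma$ and $b\neq a$, only one $(a,b)$-path meets $R\cup X$.
\end{lemma}

We will need to return to earlier stages of the construction, so we keep a record of them.

\begin{definition}\label{def:ladder}
A \emph{ladder} is a sequence $(R_i,D_i,\FF_i)_{0\leq i\leq n}$, beginning with $(\{x,y\},\emptyset,\CC)$, such that
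\begin{itemize}
\item for $i\geq1$, we have $R_{i-1}\subsetneq R_i$, $D_{i-1}\subseteq D_i$ and $\FF_i\subseteq\FF_{i-1}$, and $\FF_i$ is the family of a step with $R=R_{i-1}$, $X=R_i\setminus R_{i-1}$ and $D=D_i$;
\item for $i\geq0$, we have $h(R_i)\geq2|D_i|+3$, and $R_i$ is rigid under every colouring of $\FF_i$.
\end{itemize}
Its \emph{top} is $R_n$. The \emph{level} of a vertex $u\in R_n$ is the least $i$ with $u\in R_i$. The ladder is \emph{closed under $\varphi$} if $\varphi\in\FF_n$ and $R_n$ is closed under $\varphi$.
\end{definition}

An initial segment of a ladder is a ladder.

\begin{lemma}\label{lem:ladder}
The single triple $(\{x,y\},\emptyset,\CC)$ is a ladder. Moreover, the following hold for every ladder $(R_i,D_i,\FF_i)_{0\leq i\leq n}$, every $\varphi\in\FF_n$ and every $D\supseteq D_n$.
\begin{enumerate}[(i)]
\item We have $[\varphi]_{R_n,D}\subseteq\FF_n$.
\item If $h(R_n)\geq2|D|+3$, and $(R_n,X,D,F,\varphi)$ is a step with family $\FF$ in which at most one colour is not safe, then appending $(R_n\cup X,D,\FF)$ gives a ladder.
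\item The ladder can be prolonged, without enlarging $D_n$, into a ladder closed under $\varphi$.
\end{enumerate}
\end{lemma}

The last lemma will allow us to add ears to a closed ladder.

\begin{lemma}\label{lem:ears}
Consider a ladder closed under $\varphi$, with top $W$. Let $\gamma,s\in m(W)$ be distinct and let $\delta\notin m(W)$. Suppose that $W$ has a $(\gamma,\delta)$-tail whose foot has level $i$, and let $Q$ be a $(\gamma,\delta)$-ear of $W$ with both ends in $R_i$. Then no $(s,\gamma)$-path or $(s,\delta)$-path that is loose for $W$ meets $Q$.
\end{lemma}

\subsection*{Trunks and branches: a proof of Lemma~\ref{lem:trees}}

We first check that $T_r=R\cup X$ is elementary under every colouring of $\FF$. By (S1) and (S2), we only have to exclude two vertices of $X$ missing the same colour $b$. For $s\in\Sigma$, the $(s,b)$-path at one of them would be loose, and swapping it would contradict (S2).

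We prove more than the lemma states, by allowing a tree to end with a less constrained path. A \emph{fault} consists of a colouring of $\FF$, a sequence $v_1,\ldots,v_p$ as above, edges $e_{r+1},\ldots,e_p$ and an integer $t$ with $r\leq t<p$, such that
\begin{enumerate}[(a)]
\item $e_i$ joins $v_i$ to $T_{i-1}$, and its end in $T_{i-1}$ is $v_{i-1}$ when $i\geq t+2$;
\item the colour of $e_i$ lies in $B_i$, where
\[
B_i=C_{i-1}\ \text{ for } i\leq t,\qquad B_i=C_{i-1}\cup\Sigma_0\ \text{ for } t<i<p,\qquad B_p=m(T_{p-1});
\]
\item $v_p$ misses a colour of $m(T_{p-1})$.
\end{enumerate}
The edges $e_i$ with $i\leq t$ form the \emph{trunk}, and the others form the \emph{branch}. The sets $B_i$ increase with $i$, and $B_i\subseteq m(T_{i-1})$.

The shortest non-elementary initial segment of a tree is a fault with $t=p-1$. It therefore suffices to show that there is no fault. Suppose there is one, and choose it with $t$ minimum and then $p$ minimum. The claims below apply to every fault with these values of $t$ and $p$.

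\begin{claim}\label{cl:prefix}
Let $j<p$. Under any colouring of $\FF$ for which the edges $e_i$ with $i\leq j$ satisfy (b), the set $T_j$ is elementary.
\end{claim}

\begin{proof}
Otherwise, take the least $i$ such that $T_i$ is not elementary. Then $r<i\leq j$, and $v_1,\ldots,v_i$ is a fault with parameters $\min\{t,i-1\}$ and $i$. This contradicts minimality.
\end{proof}

In particular $T_{p-1}$ is elementary. So a colour missed by $v_j$, with $j<p$, lies outside $A$ and appears on no $e_i$ with $i\leq j$.

\begin{claim}\label{cl:tied}
Let $j<p$ and $b\in m(v_j)$. If $s\in\Sigma$ appears on no $e_i$ with $i\leq j$, then the $(s,b)$-path at $v_j$ ends in $R$.
\end{claim}

\begin{proof}
Otherwise this path is loose, and swapping it keeps us in $\FF$. The swap changes neither the edges $e_i$ with $i\leq j$ nor the missing colours in $T_{j-1}$. It makes $v_j$ miss $s\in A$, contrary to Claim~\ref{cl:prefix}.
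\end{proof}

When $v_p$ misses $c$, to \emph{move from $c$ to $d$} is to swap the $(c,d)$-path at $v_p$, after which $v_p$ misses $d$. The move is \emph{legal} if this path has no end in $T_{p-1}$ and the new colouring is again a fault, with the same vertices, the same edges and the same $t$. A legal move does not change the sets $B_i$.

\begin{claim}\label{cl:trunk}
Let $s\in\Sigma_0$ and $c\in B_{t+1}\setminus\{s\}$. A move between $s$ and $c$, in either direction, is legal, and the swapped path avoids $R$.
\end{claim}

\begin{proof}
Let $L$ be the $(s,c)$-path at $v_p$. We apply Observation~\ref{obs:rigid} if $c\in A$, and Claim~\ref{cl:tied} otherwise, noting that $s$ is not on the trunk. In both cases $L$ is loose and has no end in $T_{p-1}$. So it avoids $R$, and swapping it keeps us in $\FF$. Both colours are allowed on the whole branch. It remains to show that $L$ contains no edge $e_j$ of the trunk.

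Such an edge would have colour $c\in C_{j-1}$, and $L$ would meet $T_{j-1}$. Take the subpath of $L$ from $v_p$ to the nearest vertex of $T_{j-1}$, and use it as a branch after $v_1,\ldots,v_{j-1}$. This is a fault with $j-1<t$ in place of $t$, a contradiction.
\end{proof}

Call a colour \emph{fresh at $j$}, for $j<p$, if it belongs to $B_{j+1}$ and appears on no $e_i$ with $i\leq j$. Every colour of $m(v_j)$ is fresh at $j$. If $t<j<p-1$, it is also fresh at $j+1$, because $e_{j+1}$ is incident with $v_j$.

\begin{claim}\label{cl:fresh}
Let $j<p$. If $s\in\Sigma$ and $b\in m(T_j)\setminus A$ are both fresh at $j$, then a move between them is legal.
\end{claim}

\begin{proof}
By Claim~\ref{cl:tied}, the two vertices of $T_{p-1}$ missing $s$ and $b$ are the ends of one $(s,b)$-path. So the $(s,b)$-path at $v_p$ is loose and has no end in $T_{p-1}$. Swapping it can only recolour edges $e_i$ with $i>j$, on which both colours are allowed.
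\end{proof}

Let $z$ be the end of $e_{t+1}$ in $T_t$. We distinguish two cases.

\medskip\noindent\textbf{The branch is a single edge.}
Here $p=t+1$ and $B_{t+1}=m(T_t)$. By Claim~\ref{cl:trunk}, we may assume that $v_p$ misses a colour $s\in\Sigma_0$. Write $\Sigma_0=\{s,s'\}$. If the colour $c$ of $e_p$ is not in $A$, move from $s$ to $c$, which gives $e_p$ the colour $s$, and then from $c$ to $s'$. We may thus assume that $e_p$ has a colour in $A$ and that $v_p$ misses a colour of $\Sigma_0$.

By Observation~\ref{obs:rigid}, $z\notin R$, say $z=v_j$. Use Claim~\ref{cl:trunk} to move to a colour $b\in m(z)$. This does not recolour $e_p$. Now give $e_p$ the colour $b$, which is a change of type (K1). Then $v_j$ misses a colour of $A$, contrary to Claim~\ref{cl:prefix}.

\medskip\noindent\textbf{The branch has at least two edges.}
We first arrange that $v_p$ shares a missing colour with some $v_j$, where $t<j<p$. Let $c$ be a colour given by (c), and assume that it is not already of this kind.

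If $c\notin B_{t+1}$, then $c\in\Sigma_\delta$ for some $\delta\notin m(T_t)$. Let $v_j$ be the vertex of $T_{p-1}$ missing $\delta$, or let $j=p-1$ if there is none. Then $c$ is fresh at $j$, and Claim~\ref{cl:fresh} lets us move to a colour of $m(v_j)$.

If $c\in B_{t+1}$, then by Claim~\ref{cl:trunk} we may assume that $v_p$ misses $s$, where $\Sigma_0=\{s,s'\}$. Suppose that $e_{t+1}$ has colour $s$. If $z\in R$, move from $s$ to $s'$. Otherwise, move from $s$ to a colour of $m(z)$, and from there to $s'$. By Claim~\ref{cl:trunk} these moves are legal and their paths avoid $z$, so $e_{t+1}$ keeps its colour. In every case, $v_p$ now misses a colour of $\Sigma_0$ that is not on $e_{t+1}$. This colour is fresh at $t+1$, so we can move to a colour of $m(v_{t+1})$.

Next, we increase $j$. Suppose that $v_p$ and $v_j$ both miss $b$, with $t<j<p-1$, and let $b'\in m(v_{j+1})$. Both colours are fresh at $j+1$.
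\begin{itemize}
\item Assume that one of $b,b'$, say $\delta$, belongs to $D$. Choose $s\in\Sigma_\delta$ different from the colour of $e_{j+1}$. Then $s$ is fresh at $j+1$, and by Claim~\ref{cl:fresh} we can move from $b$ to $s$ and from $s$ to $b'$.
\item Otherwise, every $(b,b')$-chain can be swapped within $\FF$, by (K2). The $(b,b')$-path at $v_{j+1}$ ends at $v_j$, since swapping it would otherwise contradict Claim~\ref{cl:prefix}. Hence the $(b,b')$-path at $v_p$ has no end in $T_{p-1}$, and the move from $b$ to $b'$ is legal.
\end{itemize}

Eventually $v_p$ and $v_{p-1}$ miss a common colour, which we give to $e_p$ by (K1). Then $v_{p-1}$ misses the former colour of $e_p$, which belongs to $m(T_{p-2})$. This contradicts Claim~\ref{cl:prefix} and completes the proof of Lemma~\ref{lem:trees}.\qed

\subsection*{Two tails: a proof of Lemma~\ref{lem:tails}}

Take a colouring of $\FF$ and a maximal tree $v_1,\ldots,v_p$, and let $W=T_p$. By Lemma~\ref{lem:trees}, $W$ is elementary. By maximality, every colour of $m(W)\setminus\Sigma$ is closed for $W$. We show that $W$ has at most one $(a,b)$-tail for all $a\in m(W)\setminus\Sigma$ and $b\neq a$. This suffices. Indeed, two $(a,b)$-paths meeting $W$ are ended by four half-edges. At most two of these are at vertices of $W$, and each of the others ends a tail.

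Suppose that $P_1$ and $P_2$ are distinct $(a,b)$-tails, with feet $u_1$ and $u_2$. Choose the colouring, the tree, the colours and the tails so that the total length of $P_1$ and $P_2$ is minimum.

Assume first that $u_1,u_2\in R$. Then $|R|\geq2$, so there is a colour $a'\in A\setminus\Sigma$. Exchange $a$ and $a'$ outside $W$, unless they are equal. We stay in $\FF$. The ends of the two tails and the vertex of $R$ missing $a'$ are now three distinct ends of $(a',b)$-paths meeting $R$. This contradicts (S1).

We may thus assume that $u_1=v_j$ and $u_2\in T_j$. Let $c\in m(u_1)$. As $W$ is elementary, $c\notin A$, so $c$ is closed for $W$. Pull $P_1$ in with $c$. By (K1), the new colouring is in $\FF$. Under this colouring, $v_1,\ldots,v_{\max\{j,r\}}$ is still a tree. Extend it to a maximal tree, and let $W'$ be the corresponding set.

The set $W'$ is elementary and $u_1$ now misses $b$. Hence $b\notin A$, and $b$ is closed for $W'$. In particular, $W'$ contains the second vertex of $P_2$. Both $P_1$ and $P_2$ now alternate between $b$ and $c$, and their last vertices each miss one of these colours.

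If $c\in m(W')$, then $c$ is closed for $W'$ too, and $W'$ contains $P_1$ and $P_2$. It then has three vertices missing $b$ or $c$, which is impossible. So $c\notin m(W')$, and the last vertices of $P_1$ and $P_2$ lie outside $W'$. Therefore $P_1$ and $P_2$ each contain a $(b,c)$-tail of $W'$, and the second of these is shorter than $P_2$. This contradicts minimality.\qed

\subsection*{Rungs: a proof of Lemma~\ref{lem:ladder}}

Let $\varphi\in\CC$. A single vertex is always rigid, so the hypothesis on $x$ and $y$ makes $(\{x\},\{y\},\emptyset,\emptyset,\varphi)$ a step. Let $\Sigma$ consist of two colours missed by $x$. By Lemma~\ref{lem:tails}, only one $(a,b)$-path meets $\{x,y\}$ when $a\in m(y)$. By symmetry, the same holds when $a\in m(x)$. So $\{x,y\}$ is rigid under every colouring of $\CC$. As $h(\{x,y\})\geq4$, the first assertion follows.

Item (i) is trivial for $n=0$. For $n\geq1$, the conditions defining $\FF_n$ only concern the missing colours in $R_{n-1}$ and the edges incident with $R_n$ that have a colour in $m(R_{n-1})\cup D_n$. These are preserved throughout $[\varphi]_{R_n,D}$.

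For (ii), we have $\FF\subseteq\FF_n$ by (i), so we only need to prove that $R_n\cup X$ is rigid under every colouring of $\FF$. Let $A=m_\varphi(R_n)$, so that $|A|\geq2|D|+3$. Pick $\gamma\in A$ such that all the other colours of $A$ are safe, and choose $\Sigma\subseteq A\setminus\{\gamma\}$. Lemma~\ref{lem:trees} shows that $R_n\cup X$ is elementary. Lemma~\ref{lem:tails} shows that loose $(\gamma,b)$-paths avoid $R_n\cup X$, so $\gamma$ is safe as well. For any given colour $a$, we can now choose $\Sigma$ avoiding $a$ and apply Lemma~\ref{lem:tails} again. This proves rigidity.

For (iii), suppose that an edge with a colour in $m_\varphi(R_n)$ joins $R_n$ to a vertex $v\notin R_n$. This edge keeps its colour throughout $[\varphi]_{R_n,D_n}$. By (i) and Observation~\ref{obs:rigid}, $(R_n,\{v\},D_n,\emptyset,\varphi)$ is a step, and all colours of $m_\varphi(R_n)$ are safe. Apply (ii), and repeat until the top is closed.\qed

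\subsection*{Ears: a proof of Lemma~\ref{lem:ears}}

Suppose that such a loose path $L$ meets $Q$. As $W$ is rigid, $L$ avoids $W$. Let $Z$ consist of the edges of $Q$, the edges of $L$, and the two half-edges that end $L$. The set $Z$ stays fixed, although its elements will be recoloured. We claim that
\begin{equation}\label{eq:two}
|Z\cap\partial Y|\geq2\quad\text{for every vertex set $Y$ containing both ends of $Q$.}
\end{equation}
If $Q$ has a vertex outside $Y$, then two edges of $Q$ leave $Y$. Otherwise $L$ has a vertex in $Y$, and following $L$ from it in each direction leads to an element of $\partial Y$.

Let $u$ be the foot of the tail, and choose $\beta\in m(u)$. We can permute the colours of $m(W)$ arbitrarily outside $W$, and by (K1) this keeps us in $\FF_n$. Since $|m(R_0)|\geq4$, we may therefore assume that $\gamma,s\in m(R_0)\setminus\{\beta\}$. The colour $\gamma$ is fixed from now on.

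A \emph{position} consists of a ladder closed under a colouring $\varphi$, with top $W$, a colour $\delta\notin m(W)$, a $(\gamma,\delta)$-tail $P$ of $W$ whose foot $u$ has level $i$, and a colour $\beta\in m(u)$, such that
\begin{itemize}
\item both ends of $Q$ are in $R_i$, and the two half-edges of $Z$ are at vertices outside $W$;
\item $\gamma$, and every colour on $Z$ other than $\delta$, belongs to $m(R_i)\setminus\{\beta\}$.
\end{itemize}
We have just exhibited a position. Choose one with $|R_i|$ maximum.

Pull $P$ in with $\beta$. This begins by exchanging $\gamma$ and $\beta$ outside $W$. As $\beta$ was not on $Z$, the colour $\gamma$ now appears on $Z$ only inside $W$, if at all. The first edge $f$ of $P$ has colour $\beta$, and it is the only edge leaving $W$ with colour $\beta$ or $\gamma$. Follow the $(\gamma,\beta)$-chain from $u$ through $f$. It never returns to $W$, and we let $P'$ be the path traversed, together with its final half-edge.

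Now swap all the $(\gamma,\beta)$-chains disjoint from $W$, and call the resulting colouring $\psi$. Outside $W$, this exchanges $\gamma$ and $\beta$ everywhere except on $P'$. We have
\[
m_\psi(R_i)=\bigl(m_\varphi(R_i)\setminus\{\beta\}\bigr)\cup\{\delta\}.
\]
Consequently, under $\psi$, every element of $Z$ either has a colour in $m_\psi(R_i)$, or has colour $\beta$ and lies on $P'$.

All the chains we have swapped avoid the vertices of level less than $i$ and have no edge inside $R_i$. So $\psi\in\FF_i$, by (K1) if $i\geq1$ and trivially if $i=0$. Cut the ladder after its triple of index $i$, and use Lemma~\ref{lem:ladder}(iii) to prolong it into a ladder closed under $\psi$. Let $W'$ be the new top.

Each colour of $m_\psi(R_i)$ appears exactly once in $\partial W'$, on a half-edge at a vertex of $R_i\subseteq W$, and this half-edge is not in $Z$. So all the elements of $Z\cap\partial W'$ have colour $\beta$ and lie on $P'$. By~\eqref{eq:two} there are at least two of them. This has three consequences:
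\begin{itemize}
\item $\beta\notin m_\psi(W')$, since otherwise $\beta$ would appear only once in $\partial W'$;
\item the half-edges of $Z$ are therefore at vertices outside $W'$;
\item $P'$ has a vertex in $W'$ other than $u$.
\end{itemize}

Let $u'$ be the last vertex of $P'$ in $W'$. It is not in $W$, so its level in the new ladder is greater than $i$. The end of $P'$ misses $\gamma$ or $\beta$ and is not in $R_i$, so it is outside $W'$. Hence the part of $P'$ starting at $u'$ is a $(\gamma,\beta)$-tail of $W'$. Any colour $\beta'\in m_\psi(u')$ lies outside $m_\psi(R_i)$, as $W'$ is elementary. We obtain a position in which $\beta$ and $\beta'$ play the roles of $\delta$ and $\beta$, and in which $R_i$ is replaced by a larger set. This is a contradiction.\qed

\section{Climbing the ladder}\label{sec:proof}

It remains to show that a closed ladder can always be prolonged unless its top is the set we are looking for. Each such prolongation adds at most one colour to $D_n$, which costs two reserved colours. It also adds at least two vertices, whose missing colours cover that cost.

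\begin{proof}[Proof of Theorem~\ref{th:dense}]
Consider the ladders $(R_i,D_i,\FF_i)_{0\leq i\leq n}$ that are closed under some colouring $\varphi$ and whose top $W$ satisfies
\[
h(W)\geq2|D_n|+5 .
\]
There is such a ladder. Indeed, Lemma~\ref{lem:ladder} gives a closed ladder with $D_n=\emptyset$. Its top has odd size, so it contains a vertex other than $x$ and $y$, and $h(W)\geq5$. Choose such a ladder with $|W|$ maximum, and let $A=m_\varphi(W)$.

If every colour appears exactly once in $\partial W$, then every colour appears on $(|W|-1)/2$ edges of $H[W]$, and $S=W$ is the desired set. Suppose not. As $|W|$ is odd, some colour $\delta\notin A$ appears on at least three edges leaving $W$. Among these edges, let $f$ be one whose end $u\in W$ has the largest level $i$, and let $v$ be its other end.

Set $D=D_n\cup\{\delta\}$, so that $h(W)\geq2|D|+3$, and let $\GG=[\varphi]_{W,D}$. By Lemma~\ref{lem:ladder}(i), $\GG\subseteq\FF_n$. Under every colouring of $\GG$, the set $W$ is rigid and closed, its set of missing colours is $A$, and the edges of colour $\delta$ leaving it are the same. We now find a step from $W$ in which at most one colour is not safe.

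\begin{itemize}
\item Assume that $v$ misses no colour of $A$ under any colouring of $\GG$. Then $(W,\{v\},D,\emptyset,\varphi)$ is a step, and all colours of $A$ are safe.

\item Otherwise, replacing $\varphi$ by another colouring of $\GG$, we may assume that $v$ misses some $\gamma\in A$ under $\varphi$. Then $f$ alone is a $(\gamma,\delta)$-tail of $W$. Only one $(\gamma,\delta)$-path meets $W$, and it has an end in $W$, so there is no other $(\gamma,\delta)$-tail. The remaining edges of colour $\delta$ leaving $W$ are thus paired up by $(\gamma,\delta)$-ears, and there is at least one such ear. Let $X$ be the set of internal vertices of all these ears, and let $F$ be the set of their edges. Let $\FF$ consist of the colourings of $\GG$ that coincide with $\varphi$ on $F$.

Under any colouring of $\FF$, these paths are still $(\gamma,\delta)$-ears, and they still contain every edge of colour $\delta$ leaving $W$ except $f$. So $f$ starts a $(\gamma,\delta)$-tail. By the choice of $f$, all the ears have their ends in $R_i$. Lemma~\ref{lem:ears} shows that, for $s\in A\setminus\{\gamma\}$, no loose $(s,\gamma)$-path or $(s,\delta)$-path meets $X$.

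If a vertex of $X$ missed a colour $s\in A$, then $s\neq\gamma$, and the $(s,\gamma)$-path at that vertex would be loose by Observation~\ref{obs:rigid}. We have just excluded this, so $(W,X,D,F,\varphi)$ is a step. The edges of $F$ have colour $\gamma$ or $\delta$ and each has an end in $X$, so every colour of $A\setminus\{\gamma\}$ is safe.
\end{itemize}

In both cases, items (ii) and (iii) of Lemma~\ref{lem:ladder} give a ladder closed under $\varphi$, whose last set of colours is $D$ and whose top $W'$ strictly contains $W$. Both $|W|$ and $|W'|$ are odd, so
\[
h(W')\geq h(W)+2\geq2|D|+5 .
\]
This contradicts the maximality of $|W|$.
\end{proof}

\section{Conclusion}

Together with Theorem~\ref{th:narboni}, our results reduce Question~\ref{qu:vizing} to the $(\Delta+1)$-colourings of $\Delta$-edge-colourable multigraphs with parallel edges. In that case no colour can be emptied in advance. If one colour is instead set aside to receive a class of the target colouring, then a vertex of maximum degree that misses this colour misses no other. The proof of Lemma~\ref{lem:trees} needs a missing colour at every vertex of a tree, so a further idea is required.

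Our proof also gives no polynomial bound on the number of Kempe changes, because the case distinction in Section~\ref{sec:proof} ranges over a whole family of colourings. It would be interesting to know whether the argument can be made efficient while remaining short.

\end{document}
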